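# A short proof that basic LP gaps survive polynomially many Sherali–Adams levels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ghosh and Tulsiani proved that, for every constraint satisfaction problem, an integrality gap for the basic linear program yields almost the same gap for $\Omega(\log N/\log\log N)$ levels of the Sherali–Adams hierarchy on $N$ variables. We give a short, self-contained proof, which also improves the number of levels to $N^{\Omega(1)}$. A rational LP solution defines a cover of the incidence graph. We put locally defined Gaussians on this cover, and each variable takes the value attached to its largest Gaussian.

## 1. Introduction

### Definitions

Fix an alphabet $\mathbb Z_q$ and an arity $k$. An *instance* $\Phi$ consists of a set of variables and a nonempty list of constraints. A constraint $C$ has a set $S_C$ of at most $k$ variables and a payoff $f_C:\mathbb Z_q^{S_C}\to[0,1]$. The value of an assignment is its average payoff, and $\mathrm{OPT}(\Phi)$ is the largest value.

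A *copy* of a constraint is obtained by renaming its variables injectively. For a predicate $f:\mathbb Z_q^k\to\{0,1\}$, the problem MAX $k$-CSP$(f)$ allows the constraints $f(x_{i_1}+b_1,\dots,x_{i_k}+b_k)$. This class is closed under taking copies.

A *basic LP solution* $\mu$ consists of a distribution $\mu_v$ on $\mathbb Z_q$ for each variable $v$ and a distribution $\mu_C$ on $\mathbb Z_q^{S_C}$ for each constraint $C$. The marginal of $\mu_C$ at each $v\in S_C$ must be $\mu_v$. The value of $\mu$ is $\mathrm{val}(\mu)=\mathbb E_C\,\mathbb E_{\mu_C}f_C$, and $\mathrm{LP}(\Phi)$ is the largest such value.

For $t\ge k$, a *level-$t$ Sherali–Adams solution* consists of a distribution $D_S$ on $\mathbb Z_q^S$ for each set $S$ of at most $t$ variables. These must be *consistent*: for $T\subseteq S$, the marginal of $D_S$ on $T$ is $D_T$. The value is $\mathbb E_C\,\mathbb E_{D_{S_C}}f_C$, and $\mathrm{SA}_t(\Phi)$ is the largest such value.

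An instance is a *$(c,s)$ gap* for a relaxation if the relaxation has value at least $c$ while $\mathrm{OPT}<s$.

### Previous results

Ghosh and Tulsiani [GT] proved the following. If MAX $k$-CSP$(f)$ has a $(c,s)$ gap for the basic LP, then for every $\varepsilon>0$ there is $c_\varepsilon>0$ such that, for infinitely many $N$, it has an $N$-variable $(c-\varepsilon,s+\varepsilon)$ gap for $c_\varepsilon\log N/\log\log N$ levels. The same bound appears in their journal version and in [G]. To my knowledge it is the best known bound for general CSPs, and theirs is the only known proof.

Polynomially many levels were known for particular problems. Examples are Max-Cut and Unique Games, due to Charikar, Makarychev and Makarychev [CMM], and Generalized Max-Dicut, due to Lee [L].

### The result

**Theorem.** *Let $\Phi_0$ be a $(c,s)$ gap for the basic LP, and let $\varepsilon>0$. There is $\delta>0$ such that, for every sufficiently large $N$, some instance $\Phi$ on $N$ variables, made of copies of constraints of $\Phi_0$, satisfies*
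$$\mathrm{OPT}(\Phi)<s+\varepsilon
\qquad\text{and}\qquad
\mathrm{SA}_{\lceil N^\delta\rceil}(\Phi)\ge c-\varepsilon .$$

Since $\mathrm{SA}_t$ is nonincreasing in $t$, this contains the theorem of [GT] for all $f,k,q,c$ and $s$.

### What is simpler, and what is new

Both proofs start from a random instance of logarithmic girth. The proof in [GT] then uses:

- degree pruning and a local sparsity estimate;
- a path-decomposition lemma of Arora, Bollobás, Lovász and Tourlakis;
- the local embedding theorem of [CMM];
- a consistent version of the Euclidean partitioning theorem of Charikar, Chekuri, Goel, Guha and Plotkin;
- propagation of distributions along trees inside the parts.

We replace all of these by Lemmas 1 and 2, which need nothing of the graph except its girth. The only outside facts we use are the inequalities of Markov and Hoeffding, elementary properties of Gaussian vectors, and the rationality of the vertices of a rational polytope.

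Several ideas are borrowed.

- The random instance in Lemma 3 is essentially that of [GT], which follows [KTW].
- The plan of rounding locally defined Gaussians comes from [CMM]. So do exponentially decaying correlations, random edge deletion and a small diagonal correction. Lee [L] extended that plan to larger alphabets for his problem.
- Rounding to the largest of several Gaussians goes back to Frieze and Jerrum [FJ].
- Reading a rational LP solution as matched multisets, or as a graph cover, is familiar from the theory of the basic LP [KOTYZ, TZ] and from LP decoding [VK].

The main new step is to put the Gaussians on this cover. The rounding analysis is then the same for every predicate, and no partitioning is needed. The second simplification is a one-paragraph proof, from girth alone, that the Gaussians exist.

## 2. Local covariance matrices from girth

The girth of a graph is the length of its shortest cycle. Paths have no repeated vertices.

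**Lemma 1.** *Let $0<\eta<1$, and let $r,L$ be positive integers with $r^5L^2(1-\eta)^L\le\eta$. Let $H$ be a graph of girth greater than $2L$, with graph distance $d$. Define*
$$K(x,y)=\begin{cases}(1-\eta)^{d(x,y)}&\text{if } d(x,y)\le L,\\ 0&\text{otherwise.}\end{cases}$$
*Then the restriction of $K+\eta I$ to any set $U$ of at most $r$ vertices is positive semidefinite.*

**Proof.** By the girth assumption, any two vertices are joined by at most one path of length at most $L$. Let $H_U$ consist of $U$ and all such paths between vertices of $U$. It has at most $r^2L$ vertices. It therefore has at most $r^4L^2$ paths of length exactly $L$, since each is determined by its endpoints.

Delete each edge of $H_U$ independently with probability $\eta$. For $x,y\in U$, let $P(x,y)$ be the probability that $x$ and $y$ lie in the same component of what remains. For every $z\in\mathbb R^U$,
$$z^{\mathsf T}Pz=\mathbb E\sum_{\text{components }A}\Big(\sum_{x\in A\cap U}z_x\Big)^2\ge0 .$$

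The probability that $x$ and $y$ are joined by a surviving path of length at most $L$ is exactly $K(x,y)$. If they are joined by a longer surviving path, then some path of length exactly $L$ survives. Hence
$$0\le P(x,y)-K(x,y)\le r^4L^2(1-\eta)^L\le \eta/r .$$
By Cauchy–Schwarz,
$$z^{\mathsf T}Kz\ \ge\ z^{\mathsf T}Pz-\frac{\eta}{r}\Big(\sum_{x\in U}|z_x|\Big)^2\ \ge\ -\eta\|z\|_2^2 .\qquad\blacksquare$$

## 3. From the basic LP to Sherali–Adams

The *incidence graph* $G$ of an instance has a node for each variable and for each constraint, with an edge $Cv$ whenever $v\in S_C$.

Write $[Q]=\{1,\dots,Q\}$. Let $(Y_a,Z_a)$, for $a\in[Q]$, be independent centered Gaussian pairs, each with variances $1+\eta$ and covariance $1-\eta$. Put
$$p_Q(\eta)=\Pr\big[\arg\max_a Y_a\ne\arg\max_a Z_a\big].$$
For fixed $Q$,
$$p_Q(\eta)\to0\quad\text{as }\eta\to0. \tag{1}$$
Indeed, we may take $Y=\xi+\sqrt\eta\,\xi'$ and $Z=\xi-\sqrt\eta\,\xi'$, where $\xi,\xi'$ are independent standard Gaussian vectors in $\mathbb R^Q$. Almost surely $\xi$ has a unique largest coordinate, and then both maximizers equal that coordinate for all small $\eta$. Bounded convergence gives (1).

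**Lemma 2.** *Let $\Phi$ have an incidence graph $G$ of girth greater than $2L$, where $L$ is a positive integer. Let $\mu$ be a basic LP solution whose probabilities are all multiples of $1/Q$. If $0<\eta<1$, $t>k$ and $(Qt)^5L^2(1-\eta)^L\le\eta$, then*
$$\mathrm{SA}_t(\Phi)\ge \mathrm{val}(\mu)-k\,p_Q(\eta).$$

**Proof.** *The cover.* For each node $u$ of $G$, variable or constraint, choose a list $\lambda_u(1),\dots,\lambda_u(Q)$ whose uniformly random entry has distribution $\mu_u$. For $v\in S_C$, the lists $(\lambda_C(a)_v)_{a\in[Q]}$ and $(\lambda_v(a))_{a\in[Q]}$ contain each letter equally often, because $\mu_C$ has marginal $\mu_v$. So there is a permutation $\pi_{Cv}$ of $[Q]$ with
$$\lambda_v(\pi_{Cv}(a))=\lambda_C(a)_v\qquad\text{for all }a\in[Q]. \tag{2}$$
Let $H$ be the graph on $V(G)\times[Q]$ that joins $(C,a)$ to $(v,\pi_{Cv}(a))$ for every edge $Cv$ of $G$ and every $a$.

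Each edge of $G$ has become a matching. Hence every path or cycle in $H$ projects to a walk in $G$ that never immediately reverses an edge. If such a walk returns to a node, it contains a cycle, and so has length greater than $2L$. It follows that $H$ has girth greater than $2L$, and that
$$d\big((u,a),(u,b)\big)>2L\qquad\text{whenever }a\ne b. \tag{3}$$

*The distributions.* Let $K$ be the matrix of Lemma 1 for $H$, and let $W$ be a set of at most $t$ nodes of $G$. By Lemma 1 with $r=Qt$, there is a centered Gaussian vector $(g_{u,a})_{u\in W,\,a\in[Q]}$ whose covariance is the restriction of $K+\eta I$.

By (3), the $Q$ coordinates at any one node are independent and identically distributed. Thus
$$a_u=\arg\max_{a\in[Q]}g_{u,a}$$
is almost surely unique and is uniform on $[Q]$. Give each variable $v\in W$ the value $X_v=\lambda_v(a_v)$.

For a set $S$ of at most $t$ variables, let $D_S$ be the law of $(X_v)_{v\in S}$. This law is the same for every choice of $W\supseteq S$, because the covariance of the Gaussians on $S\times[Q]$ does not depend on $W$. The distributions $D_S$ are therefore consistent.

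*The value.* Fix a constraint $C$ and take $W=S_C\cup\{C\}$. For a fixed $v\in S_C$, consider the $Q$ pairs
$$\big(g_{C,a},\ g_{v,\pi_{Cv}(a)}\big),\qquad a\in[Q].$$
Each pair sits on an edge of $H$, so it has variances $1+\eta$ and covariance $1-\eta$. By (3) and the triangle inequality, vertices in different pairs are at distance at least $2L>L$. The pairs are therefore uncorrelated, and hence independent. So $a_v=\pi_{Cv}(a_C)$ except with probability $p_Q(\eta)$.

With probability at least $1-k\,p_Q(\eta)$ this equality holds for every $v\in S_C$. In that case (2) gives $(X_v)_{v\in S_C}=\lambda_C(a_C)$. Since $\lambda_C(a_C)$ has distribution $\mu_C$ and $0\le f_C\le1$,
$$\mathbb E_{D_{S_C}}f_C\ge\mathbb E_{\mu_C}f_C-k\,p_Q(\eta).$$
Averaging over $C$ finishes the proof. $\blacksquare$

## 4. Instances of large girth

This step is the standard argument by sampling and deletion.

**Lemma 3.** *Let $\mu^0$ be a basic LP solution of $\Phi_0$ whose probabilities are multiples of $1/Q$, and let $0<\varepsilon<1$. There is $B\ge2$ such that, for all large $N$, some instance $\Phi$ on $N$ variables, made of copies of constraints of $\Phi_0$, has the following properties.*

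1. *Its incidence graph has girth greater than $2L$, where $L=\lfloor\frac12\log_BN\rfloor$.*
2. *$\mathrm{OPT}(\Phi)\le\mathrm{OPT}(\Phi_0)+\varepsilon$.*
3. *It has a basic LP solution of value at least $\mathrm{val}(\mu^0)-\varepsilon/2$ whose probabilities are multiples of $1/Q$.*

**Proof.** Let $\Phi_0$ have $n_0$ variables and $m_0$ constraints. Put
$$n=\lfloor N/n_0\rfloor,\qquad \gamma=\lceil 2(n_0\ln q+1)/\varepsilon^2\rceil,\qquad B=\gamma m_0n_0 .$$
Replace each variable $i$ by a block $V_i$ of $n$ variables, and add $N-n_0n$ unused variables. Make $\gamma n$ independent random copies of each constraint of $\Phi_0$. In each copy, every variable $i$ of the constraint is replaced by an independent uniform element of $V_i$. This gives $m=\gamma m_0n$ constraints.

*LP value.* Give each variable in $V_i$ the distribution $\mu^0_i$, each copy of $C$ the distribution $\mu^0_C$, and each unused variable a fixed value. This is a basic LP solution of value exactly $\mathrm{val}(\mu^0)$.

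*Optimum.* Fix an assignment $\sigma$ to the variables in the blocks. Reading $\sigma$ at one independent uniform element of each block gives a random assignment to $\Phi_0$. The expected value of that assignment equals the expected value of $\sigma$ in the random instance, which is therefore at most $\mathrm{OPT}(\Phi_0)$. By Hoeffding's inequality and a union bound, the probability that some $\sigma$ has value above $\mathrm{OPT}(\Phi_0)+\varepsilon/2$ is at most
$$q^{n_0n}e^{-\varepsilon^2m/2}\le e^{-n}<\tfrac12 .$$

*Short cycles.* A cycle of length $2\ell$ alternates between $\ell$ distinct variables and $\ell$ distinct constraints. A given constraint contains two given variables with probability at most $n^{-2}$, and different constraints are independent. So the expected number of cycles of length at most $2L$ is at most
$$\sum_{\ell=2}^{L}\Big(\frac{n_0n\cdot m}{n^2}\Big)^{\ell}=\sum_{\ell=2}^LB^\ell\le 2B^L\le2\sqrt N .$$
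By Markov's inequality, with probability at least $1/2$ there are at most $4\sqrt N$ such cycles.

Fix an outcome with optimum at most $\mathrm{OPT}(\Phi_0)+\varepsilon/2$ and with at most $4\sqrt N$ short cycles. Delete one constraint from each short cycle. For large $N$, the deleted fraction is at most $4\sqrt N/m\le\varepsilon/2$. Deleting a fraction $\beta$ of a list of numbers in $[0,1]$ changes its average by at most $\beta$. All three properties follow. $\blacksquare$

## 5. Proof of the theorem

We may assume $\varepsilon<1$. The basic LP solutions of $\Phi_0$ form a rational polytope, so there is a rational optimal solution $\mu^0$. Let $Q$ be a common denominator of its probabilities. By (1), choose $\eta\in(0,1)$ with $k\,p_Q(\eta)\le\varepsilon/2$.

Take $B$, $L$ and $\Phi$ from Lemma 3, so that $\mathrm{OPT}(\Phi)<s+\varepsilon$. Set
$$\delta=\frac{\eta}{12\ln B},\qquad t=\lceil N^\delta\rceil .$$
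Then $(1-\eta)^L\le e^{-\eta L}\le eN^{-6\delta}$, and so
$$(Qt)^5L^2(1-\eta)^L=O\big(N^{-\delta}\log^2N\big).$$
For large $N$ this is at most $\eta$, and $t>k$. Lemma 2 now gives
$$\mathrm{SA}_t(\Phi)\ge (c-\varepsilon/2)-\varepsilon/2=c-\varepsilon.\qquad\blacksquare$$

## 6. Consequences

The results cited in this section are not used in the proof above.

**General linear programs.** A relaxation *achieves a $(c,s)$-approximation* if its value is at most $c$ whenever $\mathrm{OPT}\le s$. Kothari, Meka and Raghavendra [KMR, Theorem 1.2] prove the following for Boolean CSPs, with constants $0<h<h'$. If $t(n)$ Sherali–Adams levels do not achieve a $(c,s)$-approximation on $n$ variables, then no LP relaxation of size at most $n^{h\,t(n)}$ achieves one on $n^{h'}$ variables. Combining this with our theorem, applied with $\varepsilon/2$, gives the following.

**Corollary.** *Let $f$ be a Boolean predicate such that MAX $k$-CSP$(f)$ has a $(c,s)$ gap for the basic LP. For every $\varepsilon>0$ there is $\delta'>0$ such that, for infinitely many $N$, no LP relaxation in the sense of [KMR] of size at most $2^{N^{\delta'}}$ achieves a $(c-\varepsilon,s+\varepsilon)$-approximation on $N$ variables.*

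The level bound of [GT] gives only a quasipolynomial size bound in this way.

**The exponent cannot be an absolute constant.** Hopkins, Schramm and Trevisan [HST] show that for every $\alpha>0$ there is $\beta>0$ such that $N^\alpha$ levels approximate Max-Cut within a factor $1/2+\beta$. Large complete graphs are $(1,1/2+\varepsilon)$ gaps for the basic LP. So no single $\delta>0$ works for all $\Phi_0$ and $\varepsilon$, and the form $N^\delta$ in the theorem is best possible in general.
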